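\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\AGr}{\overline{\mathrm{Gr}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The kinematic formula for sets of infinite total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The principal kinematic formula is known for several classes of singular sets, all of finite total curvature. We determine exactly which compact subsets of euclidean space satisfy it against every convex body, with the Betti numbers of the intersections integrable: they are the sets whose affine sections have integrable Betti numbers. Such a set may have infinite total curvature, yet every smooth valuation can be evaluated on it. For a pair of such sets we prove the kinematic formulas under a condition resembling that of Young's integral, with sharp exponents. As an application, the intrinsic volumes of a $C^{1,\alpha}$ isometrically embedded Riemannian $d$-manifold exist and are given by Weyl's formula when $\alpha>\frac{d-1}{d+1}$.
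\end{abstract}

\maketitle

\section{Introduction}

The principal kinematic formula states that if $X,Y\subset\RR^n$ are sufficiently regular compact sets, then
\begin{equation}\label{eq:pkf}
\int_G\chi(X\cap gY)\,dg=\sum_{k+l=n}c_{kl}\,\mu_k(X)\mu_l(Y),
\end{equation}
where $G$ is the group of rigid motions and the $\mu_k$ are the intrinsic volumes. It is due to Blaschke for convex bodies, to Santal\'o and Chern for smooth domains, to Federer \cite{federer} for sets of positive reach, to Fu \cite{fu94} for subanalytic sets, and to Fu, Pokorn\'y and Rataj \cite{pr,fpr} for WDC sets, which are defined by differences of convex functions. In each case the set carries a normal cycle of finite mass. The same current is what allows the smooth valuations of Alesker, and the Riemannian curvature measures of Fu and Wannerer \cite{fw}, to be applied to singular sets.

How much regularity does \eqref{eq:pkf} really require? The question is posed at the beginning of \cite{fpr}, where it is observed that no classical smoothness class seems to provide the answer. The purpose of the present paper is to answer it. The intrinsic volumes may be defined by Crofton's formula
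\begin{equation}\label{eq:crofton}
\mu_k(X):=\int_{\AGr_{n-k}}\chi(X\cap E)\,dE ,
\end{equation}
where $E$ runs over the affine subspaces of codimension $k$. Let $\beta$ denote the sum of the \v Cech Betti numbers, and say that $X$ has {\it finite Betti variation} if all of the integrals \eqref{eq:crofton} converge with $\beta$ in place of $\chi$. This condition is plainly necessary if $\beta(X\cap gY)$ is to be integrable for every compact convex $Y$. We show that it is also sufficient, and that \eqref{eq:pkf} then holds (Corollary \ref{cor:iff}). Although phrased in terms of flat sections, the condition turns out to be invariant under diffeomorphisms. It does not imply finite total curvature. Nevertheless every smooth valuation has a natural value on $X$ (Theorem \ref{thm:val}), so that the curvature measures of Federer survive as distributions.

When both sets are rough, their roughness must be weighed jointly. We introduce a quantity $\nu_s(X)$ which counts, on average, the bars of length greater than about $s$ in the persistence barcodes of linear functions on the flat sections of $X$. It is bounded for smooth or semialgebraic sets, and it is integrable at $s=0$ precisely when $X$ has finite Betti variation. Our main result (Theorem \ref{thm:main}) is that the kinematic formulas for all of the intrinsic volumes hold as soon as
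\begin{equation}\label{eq:young}
\int_0^1\nu_s(X)\,\nu_s(Y)\,ds<\infty .
\end{equation}
Thus they hold if $\nu_s(X)=O(s^{-p})$ and $\nu_s(Y)=O(s^{-q})$ with $p+q<1$. For $n\ge3$ and $p+q\ge1$ the mean Betti number of the intersection may be infinite (Proposition \ref{prop:sharp}). The situation is parallel to that of Young's extension of the Stieltjes integral \cite{young}.

These results are deduced in Section \ref{sect:main} from two lemmas, whose proofs occupy Section \ref{sect:lemmas}. Lemma \ref{lem:key} converts information about linear functions on flat sections into information about $C^2$ functions on products. Its source is an exact sequence of sheaves relating a lattice of lines in the plane to a lattice of polygonal parabolas. Lemma \ref{lem:round} plays the part of the Federer--Fleming deformation theorem. By rounding linear functions to multiples of $s$ at the vertices of a grid of mesh $\sqrt s$, it replaces $X$ by a semialgebraic constructible function, from which the classical formulas are then inherited.

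Several ingredients have antecedents. With the number of components in place of $\beta$, the Crofton integrals are the variations of Vitushkin (cf.\ \cite{yc}). Stability of barcodes was combined with integral geometry by Cohen-Steiner and Edelsbrunner \cite{ce}, and was recently applied to the continuity of normal cycles by Cohen-Steiner and Commaret \cite{cc}. Crofton inequalities that bound barcodes by volumes appear in \cite{cgg}. Counting long bars by means of local polynomial approximation and subadditivity is the method of \cite{coarse}. The exact sequence is modeled on the description of theta functions by lines on a torus \cite{pz}, and the passage from a function on half-spaces to a constructible function follows \cite{schapira,broecker}. We work in euclidean space throughout, and do not treat other isotropic spaces or the local kinematic formulas.

The final Section \ref{sect:weyl} returns to the tube theorem of Weyl \cite{weyl}, the starting point of \cite{fw}. We show that a compact $C^{1,\alpha}$ submanifold of dimension $d$ has finite Betti variation if $\alpha>\frac{d-1}{d+1}$, that this exponent cannot be lowered, and that Weyl's theorem holds in this whole range.

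\section{Preliminaries}

\subsection{Cohomology and the classical formulas}
Fix $n\ge2$ and a field $\KK$. By a {\it space} we mean a bounded locally closed subset of a euclidean space. We write $H(W)$ for the total sheaf cohomology of $W$ with compact supports and coefficients in $\KK$, and $\beta(W):=\dim H(W)\le\infty$. If this is finite, $\chi(W)$ is the alternating sum of the dimensions. For compact $W$ this is \v Cech cohomology.

We use freely the exact sequence of a closed subset, the K\"unneth formula, continuity under decreasing intersections of closed subsets, and base change \cite{ks}. Thus a proper surjection with convex fibers induces an isomorphism, while $H(W)=0$ if $W$ admits a map whose nonempty fibers are half-open intervals. For a continuous function $y$, the exact sequence gives
\begin{equation}\label{eq:half}
\beta(W\cap\{y\le a\})\le\beta(W)+2\beta(W\cap\{y=a\}).
\end{equation}
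All the groups that occur are direct limits of cohomology groups of pairs of cubical neighborhoods. Their dimensions, and the ranks of the natural maps between them, are therefore Borel functions of the parameters.

We write motions as $gy=Ry+z$ and put $dg=dR\,dz$, where $dR$ is a probability measure. The measures $dE$ are normalized so that \eqref{eq:crofton} holds for convex bodies. A {\it constructible function} is a compactly supported, integer valued semialgebraic function $\psi$, and $\chi(\psi)$ is its Euler integral. Constructible functions have normal cycles and satisfy the kinematic formulas
\begin{equation}\label{eq:kf}
\int_G\mu_j(X\cap gY)\,dg=\sum_{k+l=n+j}c_{kl}\,\mu_k(X)\mu_l(Y),\qquad c_{kl}=\frac{k!\,\omega_k\ l!\,\omega_l}{j!\,\omega_j\ n!\,\omega_n},
\end{equation}
with products in place of intersections \cite{fu94,bk}. Here $\omega_k$ is the volume of the unit $k$-ball.

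All sets lie in a ball of fixed radius $r_0$ about the origin. The letter $C$ denotes constants that depend only on $r_0$, the dimensions, and bounds stated in the hypotheses.

\subsection{Counting long bars}
Let $u$ be a bounded lower semicontinuous function on a space $W$. We abbreviate $H(a,b]:=H(\{a<u\le b\})$, and likewise $\beta(a,b]$. For $a\le b\le c\le d$ let $\rk(a,b,c,d)$ be the rank of the natural map $H(b,d]\to H(a,c]$. Define
$$
L_s(u|W):=\int_\RR\beta(t,t+s]\,dt,\qquad N_s(u|W):=\frac1s\int_\RR\rk(t,t+s,t+2s,t+3s)\,dt .
$$
In the language of barcodes, $N_s$ counts the endpoints of the bars longer than $2s$, ignores the bars shorter than $s$, and interpolates in between. We will not need the existence of barcodes.

\begin{lemma}\label{lem:N}\
\begin{enumerate}
\item $N_{s'}\le2N_s$ for $s'\ge s$, and $N_s(\gamma u)=N_{s/\gamma}(u)$ for $\gamma>0$. Furthermore $N_s$ is additive over topological disjoint unions, and $N_s(u|W)\ge\beta(W)$.
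\item If $|u-u'|\le s$ then $N_{4s}(u)\le3N_s(u')$.
\item If $W'\subset W$ is closed, then $N_{2s}$ of any one of $W,W',W\setminus W'$ is at most three times the sum of $N_s$ of the other two.
\item $N_{8s}(u+u'|W\times W')\le6N_s(u|W)\,N_s(u'|W')$.
\item $C^{-1}L_s\le\int_0^sN_t\,dt\le CL_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $K_x$ is the kernel of $H(a,d]\to H(a,x]$, then $\rk(a,b,c,d)=\dim K_b/K_c$. So for fixed $a,d$ the rank is additive in the inner interval $(b,c]$. It decreases when the outer interval $(a,d]$ grows, since the map then factors through the original one. Covering the inner interval by intervals of length $s$, we obtain
\begin{equation}\label{eq:cover}
\int\rk(t-m,t,t+\sigma,t+\sigma+m')\,dt\le2\sigma N_s\qquad\text{if }\sigma,m,m'\ge s .
\end{equation}
These remarks give (1). Conclusion (2) follows from \eqref{eq:cover} and the inequality $\rk_u(a,b,c,d)\le\rk_{u'}(a+s,b-s,c+s,d-s)$.

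Suppose that the groups $H(a,b]$ of three filtered spaces form sequences $A\to B\to D$ that are exact in the middle and natural in the interval. Factoring through the interval $(t+s,t+5s]$, we find
\begin{equation}\label{eq:sub}
\rk_B(t,t+2s,t+4s,t+6s)\le\rk_D(t+s,t+2s,t+5s,t+6s)+\rk_A(t,t+s,t+4s,t+5s).
\end{equation}
Indeed, the elements that vanish in $D$ after the first step come from $A$. With \eqref{eq:cover} this proves (3).

For (4), round $u$ up to a coset of $s\ZZ$. The $E_2$ term of the resulting spectral sequence has dimension $\sum_t\rk(t,t+s,t+2s,t+3s)$, the sum running over the coset. For a suitable coset this is at most $N_s(u)$. Round $u'$ likewise, and let $U$ be the sum of the rounded functions. The $E_1$ complex of $U$ is the tensor product of the two $E_1$ complexes. Hence $N_s(U)=\dim E_2(U)\le N_s(u)N_s(u')$. Now apply (1) and (2).

It remains to prove (5). If $L_s<\infty$ then all the groups are finite dimensional for almost all levels, and exactness gives
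$$
2\rk(a,b,c,d)=\beta(a,c]+\beta(b,d]-\beta(a,b]-\beta(c,d].
$$
Thus $tN_t=L_{2t}-L_t$. Summing over $t=2^{-j}s$ and using (1) gives the second inequality. For the first, put $c=a+s$ and $\varrho(\epsilon,\epsilon'):=\rk(a,a+\epsilon,c,c+\epsilon')$. By continuity $\varrho(\epsilon,\epsilon)\to\beta(a,c]$ as $\epsilon\to0$. For $\epsilon,\epsilon'\le s/4$ we have
\begin{align*}
\varrho(\epsilon,\epsilon')&\le\varrho(2\epsilon,\epsilon')+\rk(a,a+\epsilon,a+2\epsilon,a+3\epsilon),\\
\varrho(\epsilon',\epsilon)&\le\varrho(\epsilon',2\epsilon)+\rk(c,c+\epsilon,c+2\epsilon,c+3\epsilon).
\end{align*}
The first line is additivity. For the second, the obstruction to extending the restriction of a class in $H(b,c+\epsilon]$ from $(b,c]$ to $(b,c+2\epsilon]$ lies in the image of $H(c+\epsilon,c+3\epsilon]\to H(c,c+2\epsilon]$. Sum over $\epsilon=2^{-j}s$, $j\ge3$, integrate over $a$, and bound $\int\varrho(s/4,s/4)\,da$ by \eqref{eq:cover}.
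\end{proof}

For a linear map put $\df:=\dim\ker+\dim\operatorname{coker}$. Given linear maps $V_4\to V_3\to V_2\to V_1$, comparison of kernels and of images shows that
\begin{equation}\label{eq:def}
\df(V_3\to V_2)\le\df(V_3\to V_1)+\df(V_4\to V_2).
\end{equation}
If $u'\le u\le u'+s$, we may apply this to $\{u'\le t-s\}\subset\{u\le t\}\subset\{u'\le t\}\subset\{u\le t+s\}$ to obtain
\begin{equation}\label{eq:stab}
\int\beta(\{u'\le t<u\})\,dt\le L_s(u)+L_s(u').
\end{equation}

\section{Sets of finite Betti variation}\label{sect:main}

\subsection{Definition and basic properties}

\begin{definition}
For a space $X\subset\RR^n$ and $s>0$ put
$$
\BB(X):=\sum_{k=0}^n\int_{\AGr_k}\beta(X\cap E)\,dE,\qquad
\nu_s(X):=\sum_{k=0}^n\int_{\AGr_k}\int_{|v|\le1}N_s\big(\ip v\cdot\,\big|\,X\cap E\big)\,dv\,dE .
$$
A compact set $X$ has {\it finite Betti variation} if $\BB(X)<\infty$. Its intrinsic volumes are then defined by \eqref{eq:crofton}.
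\end{definition}

By Lemma \ref{lem:N} (1), $\nu_s$ is within a factor of $2$ of a decreasing function of $s$, and it is bounded away from zero if $X$ is compact and nonempty. Since $N_s$ is at most the number of critical points, counted homologically, $\nu_s$ is bounded for convex sets, semialgebraic sets and smooth submanifolds. The invariant measures on flats are compatible with intersection, so
\begin{equation}\label{eq:slices}
\int_{\AGr_k}\nu_s(X\cap E)\,dE\le C\nu_s(X).
\end{equation}

\begin{proposition}\label{prop:B}
$C^{-1}\BB(X)\le\int_0^1\nu_s(X)\,ds\le C\BB(X)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:N} (5) we may replace $\int_0^1N_s\,ds$ by $L_1$. Clearly $\beta(W)\le L_1(u|W)$. Conversely, \eqref{eq:half} bounds $L_1(\ip v\cdot|X\cap E)$ by a multiple of $\beta(X\cap E)$ plus a multiple of the integral of the Betti numbers of the level sets, which are again flat sections of $X$.
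\end{proof}

\subsection{Behavior under intersection}
Let $X_i\subset\RR^{n_i}$, $i=1,\dots,m$, be compact. Consider a random function $\Phi$ on $\prod\RR^{n_i}$, with partial differentials $d_i\Phi$. Let $\gamma_1,\dots,\gamma_m$ be uniformly distributed in $[\frac12,1]$, independently of each other and of $\Phi$. We call $\Phi$ {\it admissible} if, on the product of the balls of radii $r_0+n_i$, its $C^2$ norm is bounded, and at each point the random covector $(\gamma_1d_1\Phi,\dots,\gamma_md_m\Phi)$ has a density, bounded uniformly in the point.

\begin{lemma}\label{lem:key}
If $\Phi$ is admissible and $0<s\le1$, then
$$
\EE\,N_s(\Phi|X_1\times\dots\times X_m)\le C\prod_i\nu_{s/C}(X_i).
$$
Consequently $\EE\,L_s(\Phi|X_1\times\dots\times X_m)\le C\int_0^s\prod_i\nu_t(X_i)\,dt$.
\end{lemma}

We postpone the proof to Section \ref{sect:key}.

Let $X,Y\subset\RR^n$ be compact and let $\phi$ be a $C^2$ diffeomorphism of $\RR^n$. Given $g\in G$ and an orthonormal frame $e=(e_i)$, put
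$$
u_i(x,y):=\ip{e_i}{\phi(x)-gy},\qquad Q_\rho:=\{\max\nolimits_i|u_i|\le\rho\}\subset X\times Y .
$$
Thus $Q_0$ is homeomorphic to $\phi(X)\cap gY$.

\begin{proposition}\label{prop:cubes}
For $0<\rho\le1$, with constants depending on $\phi$,
\begin{align*}
\int_G\int_{O(n)}\beta(Q_\rho\setminus Q_0)\,de\,dg&\le C\int_0^\rho\nu_t(X)\nu_t(Y)\,dt,\\
\int_G\beta(\phi(X)\cap gY)\,dg&\le C\int_0^1\nu_t(X)\nu_t(Y)\,dt .
\end{align*}
\end{proposition}

\begin{proof}
For a nonempty set $J$ of indices and signs $\varsigma_i=\pm1$, put $F:=\min_{i\in J}\varsigma_iu_i$. The tensor product over $i$ of the complexes of sheaves
\begin{equation}\label{eq:koszul}
\KK_{\{u_i>\rho\}}\oplus\KK_{\{-u_i>\rho\}}\longrightarrow\KK_{X\times Y}
\end{equation}
resolves $\KK_{Q_\rho}$. It is a subcomplex of the corresponding complex for $\rho=0$, and the terms of the quotient are sums of the sheaves $\KK_{\{0<F\le\rho\}}$. Hence $\beta(Q_\rho\setminus Q_0)\le\sum_F\beta(\{0<F\le\rho\})$.

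Only a bounded set of $g$ contributes to the left side. Translating $z$ along $\sum_J\varsigma_ie_i$ shifts $F$ by a constant. So the integral of each term is at most $C\,\EE L_\rho(F)$, where $e$ and $R$ are random and $z$ is uniformly distributed in a large ball.

Let $\Delta$ be the simplex of probability vectors $(\theta_i)_{i\in J}$, regarded as a subset of its affine hull, and omitted if $|J|=1$. Put $\Phi:=\sum_J\theta_i\varsigma_iu_i$ on $\Delta\times X\times Y$. The sublevel sets of $\Phi$ project onto those of $F$ with convex fibers, so $L_\rho(F)=L_\rho(\Phi)$. The function $\Phi$ is admissible. Indeed, with $\lambda=\sum\theta_i\varsigma_ie_i$ we have $d_x\Phi=\lambda\circ d\phi$ and $d_y\Phi=-R^{-1}\lambda$. Here $\lambda$ and $R^{-1}\lambda$ are independent and uniformly distributed on a sphere of radius at least $n^{-1/2}$. Given $e$ and $R$, the variable $z$ provides $d_\theta\Phi$ with a bounded density. Lemma \ref{lem:key} now gives the first inequality.

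If $\rho$ is a large integer then $Q_\rho=X\times Y$ whenever $Q_0\ne\emptyset$. The second inequality follows in the same way, since $L_\rho\le\rho L_1$ and $\beta(X)\beta(Y)\le C\nu_t(X)\nu_t(Y)$.
\end{proof}

\subsection{The kinematic formulas}
By a {\it lens} we mean a nonempty intersection of two ellipsoids of the form $\{\frac12\ip{Ax}x-\ip vx\le t\}$, where $A$ is symmetric with eigenvalues in $[1,2]$. Balls are lenses. A family of lenses is {\it bounded} if the parameters $v,t$ are. Such lenses are intersections of balls of a fixed radius, so their support functions have uniformly Lipschitz gradients on the sphere.

\begin{lemma}\label{lem:round}
To each compact $X$ of finite Betti variation and each small $s>0$ one may assign a constructible function $\psi^X_s$, supported in a ball of radius $C$, so that
\begin{align}
\label{eq:round1}\int_G\big|\chi(X\cap gY)-\chi(\psi_s^X\cdot g\psi_s^Y)\big|\,dg&\le C\int_0^s\nu_t(X)\nu_t(Y)\,dt,\\
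\label{eq:round2}\int_G\big|\chi(X\cap gK)-\chi(\psi_s^X\cdot1_{gK})\big|\,dg&\le C\int_0^s\nu_t(X)\,dt .
\end{align}
Here $X,Y$ are any such sets satisfying \eqref{eq:young}, and $K$ ranges over a bounded family of lenses.
\end{lemma}

The proof is given in Section \ref{sect:round}.

\begin{theorem}\label{thm:main}
Let $X,Y\subset\RR^n$ be nonempty compact sets satisfying \eqref{eq:young}. Then $X$ and $Y$ have finite Betti variation,
$$
\int_G\BB(X\cap gY)\,dg\le C\int_0^1\nu_s(X)\nu_s(Y)\,ds ,
$$
and the kinematic formulas \eqref{eq:kf} hold for $j=0,\dots,n$.
\end{theorem}

\begin{proof}
The first assertion follows from Proposition \ref{prop:B}. The inequality follows by applying Proposition \ref{prop:cubes} to $X\cap E$ and $Y$, and using \eqref{eq:slices}.

Apply \eqref{eq:round2} to balls of $n+1$ different radii. By the kinematic formula for constructible functions, the limits $m_k(X):=\lim_{s\to0}\mu_k(\psi^X_s)$ exist, and $m_k(X)=\mu_k(X)$ if $X$ is convex. By \eqref{eq:round1}, formula \eqref{eq:pkf} holds with $m_k$ in place of $\mu_k$.

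To identify $m_{n-k}(X)$, take $Y=[0,\rho]^k$ and let $\rho\to\infty$. Let $E$ be the affine hull of $gY$. Unless the relative boundary of $gY$ meets the ball containing $X$, the set $X\cap gY$ is either $X\cap E$ or empty. If it does, then \eqref{eq:half} bounds $\beta(X\cap gY)$ by the Betti numbers of the sections of $X$ by the affine hulls of the faces meeting that ball. These $g$ therefore contribute $O(\rho^{k-1})$ to the integral. So the coefficient of $\rho^k$ in \eqref{eq:pkf} is a universal multiple of the Crofton integral $\mu_{n-k}(X)$. Comparison with the case of convex $X$ shows that $m_{n-k}(X)=\mu_{n-k}(X)$. This proves \eqref{eq:pkf}.

Finally, by \eqref{eq:slices} we may apply \eqref{eq:pkf} to $X\cap E$ and $Y$ for almost every $E\in\AGr_{n-j}$. Integrating over $E$ gives \eqref{eq:kf}. All integrals converge absolutely, and the constants are those of the convex case, for which the computation is the same.
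\end{proof}

\begin{corollary}\label{cor:iff}
For a compact set $X\subset\RR^n$ the following are equivalent.
\begin{enumerate}
\item $X$ has finite Betti variation.
\item $\int_G\beta(X\cap gY)\,dg<\infty$ for every compact convex $Y$.
\item For every compact $Y$ with $\nu_s(Y)$ bounded, this integral is finite and \eqref{eq:kf} holds.
\end{enumerate}
These conditions are invariant under $C^2$ diffeomorphisms of $\RR^n$.
\end{corollary}

\begin{proof}
Proposition \ref{prop:B} and Theorem \ref{thm:main} show that (1) implies (3), which implies (2). Taking $Y$ to be large cubes of each dimension shows that (2) implies (1). If $X$ satisfies (1), then $\phi(X)$ satisfies (2) by Proposition \ref{prop:cubes}.
\end{proof}

\subsection{Smooth valuations}
Let $\mathcal V(\RR^n)$ be the Fr\'echet space of smooth valuations (cf.\ Section 2.1 of \cite{fw}). Its continuous linear functionals are the compactly supported generalized valuations of \cite{alesker}.

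Call a finite signed measure $m$ on lenses a {\it Crofton measure} if $|m|$ is dominated by the image of $dg\,dm_0(K)$ under $(g,K)\mapsto gK$, for some finite measure $m_0$ on a bounded family. It {\it represents} $\mu\in\mathcal V(\RR^n)$ if $\mu(\psi)=\int\chi(\psi\cdot1_K)\,dm(K)$ for all constructible $\psi$ supported in the ball of Lemma \ref{lem:round}. Crofton formulas for arbitrary smooth valuations were first obtained in \cite{fh}. We derive the version we need directly.

\begin{theorem}\label{thm:val}
If $X$ has finite Betti variation, then there is a unique continuous linear functional $\mu\mapsto\mu(X)$ on $\mathcal V(\RR^n)$ such that $\mu(X)=\int\chi(X\cap K)\,dm(K)$ whenever $m$ represents $\mu$. Its values on the intrinsic volumes are given by \eqref{eq:crofton}.
\end{theorem}

In particular the curvature measures $f\mapsto\Phi_k(X,f)$ of Federer are defined as distributions, and $\Phi_0(X,1)=\chi(X)$.

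\begin{proof}
If $m$ represents $\mu$, then $\mu(\psi_s^X)\to\int\chi(X\cap K)\,dm(K)$ by \eqref{eq:round2}. By the Banach--Steinhaus theorem and the proof of Theorem \ref{thm:main}, it is enough to show that every $\mu$ is represented by some $m$.

Let $\Lambda(\psi)$ be the conic normal cycle of $\psi$, a Lagrangian current in the space of pairs $(x,\xi)$. Then $\mu(\psi)=\Lambda(\psi)(\Omega)$ for a compactly supported $n$-form $\Omega$. Put $v:=\xi+Ax$. As $A$ ranges over an open set of symmetric matrices, the forms $dv:=dv_1\wedge\dots\wedge dv_n$ span a complement to the multiples of the symplectic form. By the Radon inversion formula, a smooth function on a ball is a smooth superposition of the functions $\rho(x)=(\ip ex-a)_+$, where $|e|=1$. So we may assume that $\Omega$ is a superposition, smooth and compactly supported in $(A,e,a)$, of forms $\eta(v)\rho(x)\,dv$, with the eigenvalues of $A$ in $[1,2]$.

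Put $f_v:=\frac12\ip{Ax}x-\ip vx$. For smooth compactly supported $\Psi$ define
$$
I_\Psi(\epsilon):=\iint\Psi(v,t)\,\chi(\psi\cdot1_{\{f_v+\epsilon\rho\le t\}})\,dt\,dv .
$$
With $\psi^+:=\psi\cdot1_{\{\rho>0\}}$, a change of variables gives
$$
I_\Psi(\epsilon)=\text{const}+\iint\Psi(v+\epsilon e,t-\epsilon a)\,\chi(\psi^+\cdot1_{\{f_v\le t\}})\,dt\,dv .
$$
Hence $I_\Psi''=I'_{D\Psi}$, where $D=\ip e{\partial_v}-a\partial_t$, and Taylor's formula becomes
\begin{equation}\label{eq:taylor}
I_\Psi'(0)=I_\Psi(1)-I_\Psi(0)+I_{D\Psi}(0)-\int_0^1I_{D\Psi}(\epsilon)\,d\epsilon .
\end{equation}

By the index formula for characteristic cycles (\cite{ks}, Section 9.5), for almost every $v$ we have $\chi(\psi^+\cdot1_{\{f_v\le t\}})=\sum_{f_v(x_i)\le t}\iota_i$, where $\sum\iota_i\delta_{x_i}$ is the slice of $\Lambda(\psi^+)$ at $v$. The critical value $f_v(x_i)$ has gradient $-x_i$ in $v$. Choose $\Psi$ equal to $\eta(v)$ on a sufficiently large interval of $t$. Integration by parts yields
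$$
-I'_\Psi(0)=\Lambda(\psi^+)(\eta\rho\,dv)=\Lambda(\psi)(\eta\rho\,dv).
$$
For $\epsilon\ge0$ the sets $\{f_v+\epsilon\rho\le t\}$ are lenses or empty. The group $G$ acts on the parameters $(A,v,t,e,a)$, preserving their natural measure. So the integral of \eqref{eq:taylor} over $(A,e,a)$ provides the required Crofton measure.
\end{proof}

\subsection{The exponents cannot be improved}

\begin{proposition}\label{prop:sharp}
Let $n\ge3$ and $0<p,q<1$ with $p+q\ge1$. Then there are compact sets with $\nu_s(X)=O(s^{-p})$ and $\nu_s(Y)=O(s^{-q})$ such that $\int_G\beta(X\cap gY)\,dg=\infty$.
\end{proposition}

\begin{proof}
Consider the planar comb consisting of the base $[0,1]\times\{0\}$ and the teeth $\{2^{-i}\}\times(0,\ell_i]$, where $\ell_i=i^{-1/p}$. Let $X$ be its product with $[0,1]$. Let $Y$ be the product with $[0,1]^{n-2}$ of the comb with teeth of lengths $\ell_j'=j^{-1/q}$. Each tooth gives rise to a {\it fin}, namely a box with one facet, its {\it foot}, removed.

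A flat section of a fin has $\beta=1$ if the flat meets the box but not the foot, and $\beta=0$ otherwise. By Crofton's formula, a fin of height $\ell$ has $\BB=O(\ell)$. By Proposition \ref{prop:B} and Lemma \ref{lem:N} (3), it has $\nu_s\le C\min(1,\ell/s)$. The complement of the base is the topological disjoint union of the fins, so
$$
\nu_s(X)\le C+C\sum_i\min(1,\ell_i/s)=O(s^{-p}),
$$
and likewise for $Y$.

For $R$ in a nonempty open set, the feet of $X$ and of $gY$ are parallel to complementary subspaces of a hyperplane, and the two families of fins point to opposite sides of it at a definite angle. Then, for a set of $z$ of measure at least $C^{-1}\min(\ell_i,\ell_j')$, the $i$th fin of $X$ meets the $j$th fin of $gY$ in a compact segment that avoids both feet. This segment is a component of $X\cap gY$. Since $\sum_{i,j}\min(\ell_i,\ell'_j)=\infty$, the assertion follows.
\end{proof}

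\section{Proofs of Lemmas \ref{lem:key} and \ref{lem:round}}\label{sect:lemmas}

\subsection{Proof of Lemma \ref{lem:key}}\label{sect:key}

\subsubsection{Lines and polygonal parabolas}
Given $\delta,\kappa>0$, let $\Pi$ be the continuous function that vanishes on $[0,\delta]$, is affine on each $[i\delta,(i+1)\delta]$, and whose slope increases by $\kappa$ at each point $i\delta$.

\begin{lemma}\label{lem:theta}
Let $f,y$ be continuous functions on a compact space $W$, with $0<y<M\delta$, $M\in\ZZ$. Let $J\subset\ZZ$ be a finite interval and $J':=J+\{-M,\dots,M\}$. If $4s<\kappa\delta$, then for either sign
$$
\sum_{j\in J}N_{2s}\big(f+j\kappa y\pm\Pi(y)\big)\le3\sum_{j\in J'}N_s(f+j\kappa y)+3\sum_iN_s\big(f\,\big|\,W\cap\{y=i\delta\}\big).
$$
\end{lemma}

\begin{proof}
By scaling we may assume that $\delta=\kappa=1$. A {\it line} is a function $\ell(y)=jy+k$ with $j\in J'$, $k\in\ZZ$. A {\it path} is a function $P(y)=jy+k\pm\Pi(y)$ with $j,k\in\ZZ$. Its {\it edges} are its restrictions to those intervals $[i,i+1]\subset[0,M]$ on which its slope lies in $J'$. Every edge lies on a line, and every such unit segment of a line is an edge of exactly one path.

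Let $I_P$ be the union of the intervals carrying the edges of $P$ in the case of the sign $+$, and the interior of this union in the case of the sign $-$. For a half-open interval $\Omega=(a,b]$ of length less than $1$, consider the subsets of $W$
$$
S_\ell:=\{f+\ell(y)\in\Omega\},\quad S_P:=\{f+P(y)\in\Omega,\ y\in I_P\},\quad S_{ik}:=\{f+k\in\Omega,\ y=i\}.
$$
Only finitely many of them are nonempty.

Take the sign $+$. If $\ell$ carries the edge of $P$ over $[i,i+1]$ then $\ell\le P$, so restriction of sublevel sets gives a morphism $\KK_{S_\ell}\to\KK_{S_P}$. Multiply it by $(-1)^i$, and let $\vartheta$ be the sum of all these morphisms. We claim that
\begin{equation}\label{eq:theta}
0\longrightarrow\bigoplus_\ell\KK_{S_\ell}\xrightarrow{\ \vartheta\ }\bigoplus_P\KK_{S_P}\longrightarrow\bigoplus_{i,k}\KK_{S_{ik}}\longrightarrow0
\end{equation}
is exact, where the second map restricts $\KK_{S_P}$ to $S_{ik}$ whenever $P(i)=k$ and $i\in I_P$.

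We check this on stalks. At a point with $i<y<i+1$, the bases of the first two stalks correspond to each other through the edges over $[i,i+1]$. The diagonal entries of $\vartheta$ are $\pm1$, and any other nonzero entry has $\ell(y)<P(y)$. So $\vartheta$ is triangular and invertible there. At a point with $y=i$, there is at most one $k$ with $f+k\in\Omega$. Through $(i,k)$ pass $|J'|$ lines and $|J'|+1$ paths. Up to sign, $\vartheta$ maps each line to the difference of the two consecutive paths that have it as an edge at $(i,k)$. Thus $\vartheta$ is injective, and its image consists of the vectors whose coordinates sum to zero. This proves the claim.

For the sign $-$ we have $\ell\ge P$, and the morphisms go from $\KK_{S_P}$ to $\KK_{S_\ell}$. Now $|J'|-1$ paths pass through $(i,k)$, and each is mapped to the difference of two consecutive lines. The same argument gives \eqref{eq:theta} with the first two terms interchanged.

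Both sequences are natural in $\Omega$. Apply \eqref{eq:sub} to the resulting long exact sequences, with the paths as the middle term, and integrate over $0\le t\le1$. The sums over $k$ turn these into integrals over $\RR$. The paths with $j\in J$ have $I_P\supset y(W)$, and \eqref{eq:cover} completes the proof.
\end{proof}

\subsubsection{Tiles}
Given $\delta,\sigma>0$ and a phase $a$, consider the zigzag function
$$
h(y):=\frac\sigma\delta\dist(y-a,2\delta\ZZ).
$$
Its graph divides the strip $\RR\times(0,\sigma]$ into the lower part $\{0<t\le h(y)\}$ and the upper part $\{h(y)<t\le\sigma\}$. Each part is a topological disjoint union of triangles. Altogether there is one triangle $T_z$ over each interval $(z-\delta,z+\delta)$, $z\in a+\delta\ZZ$.

Let $X\subset\RR^n$ be compact. Choose orthonormal coordinates $x_i$ and phases $a_i\in[0,2\delta]$ independently at random. For $z$ in the resulting grid put
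$$
W_z:=\{(x,t)\in X\times\RR^n:(x_i,t_i)\in T_{z_i}\text{ for all }i\},\qquad
n_s(z,\xi):=N_s\Big(\ip\xi x-\sum t_i\,\Big|\,W_z\Big).
$$

\begin{lemma}\label{lem:tiles}
If $\delta\le1$ and $s\le\sigma\le\Lambda\delta^2$, then
$$
\EE\sum_z\int_{|\xi|\le\Lambda}n_s(z,\xi)\,d\xi\le C\nu_{s/C}(X),
$$
where $C$ depends on $\Lambda$.
\end{lemma}

\begin{proof}
The $W_z$ fall into $2^n$ classes, according to the choice of the upper or lower part in each coordinate. The topological disjoint union of each class has the form $\{h_i^-(x_i)<t_i\le h_i^+(x_i)\}$, where each $h_i^\pm$ is $0$, $\sigma$, or the zigzag $h_i$. This space is obtained from $\{h_i^-\le t_i\le h_i^+\}$ by removing the faces $t_i=h_i^-$. Apply Lemma \ref{lem:N} (3) in each coordinate, and project the resulting compact spaces to $X$ along convex fibers. We obtain
$$
\sum_zn_s(z,\xi)\le C\sum_{I\subset\{1,\dots,n\}}N_{s/2^n}\Big(\ip\xi x-\sum_{i\in I}h_i(x_i)\,\Big|\,X\Big).
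$$

Up to an affine function, $h$ is the difference of two polygonal parabolas with spacing $2\delta$ and $\kappa=2\sigma/\delta$. On $X$ their slopes are bounded in terms of $\Lambda$. Apply Lemma \ref{lem:theta} twice, with $f$ replaced by $f+py$. Integrate over $0\le p\le\kappa$ and average over the phase. For compact $W\subset X$, a coordinate $y$, and $s'<\sigma/2$, this gives
$$
\EE\int_{-L}^LN_{4s'}(f+py-h(y)|W)\,dp\le C\int_{-L-C}^{L+C}N_{s'}(f+py|W)\,dp+C\int N_{s'}(f|W\cap\{y=a\})\,da ,
$$
since $\kappa/\delta\le2\Lambda$. Use this to remove the zigzags one coordinate at a time. What remains is a sum of integrals of $N_{s/C}$ for bounded linear functions on the coordinate sections of $X$. Averaging over the coordinate system, and rescaling the linear functions, gives the assertion.
\end{proof}

\subsubsection{Conclusion of the proof}
Put $Z:=\prod X_j$ and $\sigma:=s$. Choose random coordinates and phases in each factor independently. Assign to each coordinate of the $j$th factor the height $\sigma/\gamma_j$, and list all the heights in increasing order as $\sigma_1\le\dots\le\sigma_d$. Put $\mathcal W:=Z\times\prod_i(0,\sigma_i]$, with the function $\Phi-\sum t_i$. We claim that
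\begin{equation}\label{eq:embed}
N_{\sigma_1/2}(\Phi|Z)\le N_{\sigma_1/2}\Big(\Phi-\sum t_i\,\Big|\,\mathcal W\Big).
\end{equation}

Let $K^j_t$ be the cohomology of $\{\Phi-t_1-\dots-t_j\le t\}$ in $Z\times\prod_{i\le j}(0,\sigma_i]$, and put $\sigma_{d+1}:=\sigma_1$. Projecting along $t_{j+1}$ identifies $K_t^{j+1}$ with the group $H(t,t+\sigma_{j+1}]$ of the $j$th space. So there are exact sequences
$$
K^j_{t+\sigma_{j+1}}\to K^j_t\to K^{j+1}_t .
$$
For $j\ge1$, projecting along $t_1$ instead exhibits $K_t^j$ as a group $H(t,t+\sigma_1]$. The map $K^j_{t+\sigma_1}\to K^j_t$ therefore vanishes, and $K^1\to K^2\to\dots\to K^{d+1}$ are injective. The two sides of \eqref{eq:embed} are $2/\sigma_1$ times the integrals of the ranks of $K_{t+\sigma_1/2}\to K_t$, for $K^1$ and $K^{d+1}$ respectively. This proves the claim.

Now divide each strip into its two parts. By \eqref{eq:embed} and Lemma \ref{lem:N} (1), (3),
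$$
N_s(\Phi|Z)\le C\sum_zN_{c\sigma}\Big(\Phi-\sum t_i\,\Big|\,W_z\Big),
$$
where $c$ depends only on $d$, and $W_z$ is a product of tiles $W_{z_j}$ of the factors. Take $\delta$ to be a small constant multiple of $\sqrt\sigma$, so that $\Phi$ differs on $W_z$ from its affine approximation at $z$ by at most $c\sigma/4$. By Lemma \ref{lem:N} (2) and (4), the term with index $z$ is at most $C$ times a product of one term for each factor. Multiplying the function on the $j$th factor by $\gamma_j$ restores its heights to $\sigma$. Thus
$$
N_s(\Phi|Z)\le C\sum_z\prod_jn_{\sigma/C}\big(z_j,\gamma_j\,d_j\Phi(z)\big).
$$
By admissibility, the expectation over $\Phi$ and the $\gamma_j$ is at most $C\prod_j\sum_{z_j}\int_{|\xi|\le C}n_{\sigma/C}(z_j,\xi)\,d\xi$. Lemma \ref{lem:tiles} now yields the first assertion of Lemma \ref{lem:key}. The second follows from Lemma \ref{lem:N} (5). \qed

\subsection{Proof of Lemma \ref{lem:round}}\label{sect:round}

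\subsubsection{Rounding linear functions}
Put $\delta:=\sqrt s$ and $\tau:=s^{-1}\int_0^s\nu_t(X)\,dt$. Let $\lambda\ge0$ be a smooth function supported in $(-2,2)^n$, such that the functions $\lambda_v(x):=\lambda((x-v)/\delta)$, $v\in\delta\ZZ^n$, satisfy
$$
\sum\lambda_v=1,\qquad\sum\lambda_v(x)\,v=x .
$$
A symmetric mollification of a product of hat functions will do. Write $w\sim v$ if $|w-v|_\infty\le4\delta$.

Fix $\gamma\in[\frac12,1]$ and an affine function $\alpha(x)=\ip{\alpha_1}x+\alpha_0$, where $(\alpha_1,\alpha_0)\in[0,\delta]^n\times[0,s]$. These will be chosen below. Put $\sigma:=s/\gamma$. For $(\theta,t)\in S^{n-1}\times\RR$ define
$$
\ell_v(\theta,t):=\Big\lceil\frac{\gamma(\ip v\theta-t)-\alpha(v)}s\Big\rceil-1,\qquad P_\ell(x):=\alpha(x)+s\sum_v\ell_v\lambda_v(x).
$$
The $\ell_v$ are lower semicontinuous and decreasing in $t$. Hence $\{P_{\ell(\theta,t)}(x)\le0\}$ is the epigraph $\{u(x,\theta)\le t\}$ of a lower semicontinuous function $u$ on $X\times S^{n-1}$, and
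\begin{equation}\label{eq:u}
\ip x\theta-2s\le u(x,\theta)\le\ip x\theta .
\end{equation}

Replacing $t$ by $t-\sigma$ raises every $\ell_v$ by $1$. Raise them one at a time, in a fixed order, and let $\ell^v$ be the vector reached just before the turn of $v$. This divides the {\it layer} $\{u\le t<u+\sigma\}$ into the sets $\{P_{\ell^v}\le0<P_{\ell^v}+s\lambda_v\}$. Each of these depends only on the $\ell_w$ with $w\sim v$. So the layer is the disjoint union of finitely many products $D_{v,c}\times c$. Here $D_{v,c}\subset X$, and the {\it cell} $c\subset S^{n-1}\times\RR$ is a level set of $(\ell_w)_{w\sim v}$. It is defined by inequalities
\begin{equation}\label{eq:cell}
b_w\le t-\ip w\theta<b_w+\sigma,\qquad w\sim v .
\end{equation}
In particular $\theta$ stays within $C\delta$ of a fixed unit vector $\theta_c$ on $c$. By semicontinuity, the products are the successive differences of a filtration by closed sets.

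We claim that $\gamma$ and $\alpha$ may be chosen so that
\begin{equation}\label{eq:count}
\sum_{v,c}\beta(D_{v,c})\le C\delta^{1-n}\tau .
\end{equation}
Choose them uniformly at random. For $w\sim v$ we may write $\ell^v_w=\ip jw/\delta+k+m(w-v)$, where $j\in\ZZ^n$, $k\in\ZZ$, the integer pattern $m$ belongs to a list of bounded length, and $|\delta j-\gamma\theta_c|\le C\delta$. On the support of $\lambda_v$ we then have
$$
P_{\ell^v}(x)=\ip\xi x+t'+s\sum_{w\sim v}m(w-v)\lambda_w(x),\qquad\xi=\delta j+\alpha_1,\quad t'=sk+\alpha_0 .
$$
The corresponding set $D=D(v,m,\xi,t')$ does not depend on $\gamma$, and a given $j$ can occur only for $\gamma$ in an interval of length $C\delta$. So the expectation of the sum in \eqref{eq:count} is at most
$$
C\delta\cdot\delta^{-n}s^{-1}\sum_m\int_{|\xi|\le C}\int_\RR\sum_v\beta\big(D(v,m,\xi,t')\big)\,dt'\,d\xi .
$$
Fix $m$, and let $v$ run through one residue class modulo $16\delta\ZZ^n$. The sets $D$ then form a topological disjoint union, equal to $\{f\le-t'<f+f'\}$. Here $f-\ip\xi\cdot$ and $f'$ are independent of $\xi$ and bounded in $C^2$, and $0\le f'\le s$. By \eqref{eq:stab} and Lemma \ref{lem:key}, the double integral is at most $Cs\tau$. This proves the claim.

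\subsubsection{The constructible function}
Each set $\{x:u(x,\theta)\le t\}$ is built from finitely many of the $D_{v,c}$, so
$$
\varphi(\theta,t):=\chi(\{x\in X:u(x,\theta)\le t\})
$$
is defined. It depends only on finitely many of the $\ell_v$, and by \eqref{eq:u} only on their truncations to an interval $[-C/s,C/s]$. Any integer function on a finite box of integer vectors is an integer combination of indicator functions of orthants. As $\varphi=0$ for $t\ll0$, it follows that $\varphi$ is a finite integer combination of indicator functions of sets
$$
\{t\ge\min\nolimits_{v\in S}(\ip v\theta-b_v)\},\qquad|b_v|\le r,\quad r\le C .
$$
To each such set assign the convex hull of the balls with centers $v\in S$ and radii $b_v+r$. Take the same combination of the indicator functions of these bodies, and form its Euler convolution with $(-1)^n$ times the indicator function of the open ball of radius $r$. This operation is inverse to convolution with the closed ball. The result is a constructible function $\psi=\psi_s^X$, supported in a ball of radius $C$, with
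\begin{equation}\label{eq:radon}
\chi(\psi\cdot1_{\{\ip\cdot\theta\le t\}})=\varphi(\theta,t),\qquad\chi(\psi)=\chi(X).
\end{equation}

\subsubsection{Comparison of Euler characteristics}
We denote the corresponding objects for $Y$ by primes. To prove \eqref{eq:round2}, we take instead $Y=K$, $u'(y,\theta)=\ip y\theta$ and $\psi'=1_K$. In either case only a bounded set of $g$ matters. On $X\times Y\times S^{n-1}$ put
$$
U:=u(x,\theta)+u'(y,-R^{-1}\theta)-\ip z\theta,\qquad U_0:=\ip{x-gy}\theta ,
$$
so that $U_0-4s\le U\le U_0$. The set $\{U\le a\}$ is the image, with compact intervals as fibers, of
\begin{equation}\label{eq:lift}
\{(x,y,\theta,t):u(x,\theta)\le t,\ \ u'(y,-R^{-1}\theta)\le a-t+\ip z\theta\}.
\end{equation}
Partition this set according to the values of the $\ell_v$ and $\ell'_{v'}$. By \eqref{eq:radon} and the Fubini theorem for Euler integrals,
$$
\chi(\{U\le0\})=\iint\psi(x)\psi'(y)\,\chi\big(\{(\theta,t):\ip x\theta\le t\le\ip{gy}\theta\}\big)\,d\chi(x)\,d\chi(y).
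$$
The last set is contractible if $x\ne gy$, and is a sphere if $x=gy$. Passing to the complement,
$$
\chi(\{U>0\})=(-1)^{n-1}\big(\chi(X)\chi(Y)-\chi(\psi\cdot g\psi')\big).
$$

On the other hand, for $\rho\ge0$ the set $\{U_0>\rho\}$ is fibered by open spherical caps over $\{|x-gy|>\rho\}\subset X\times Y$. Integration along the fibers identifies their cohomology groups, naturally in $\rho$, with a shift of degree by $n-1$. Let $Q_\rho$ be as in Proposition \ref{prop:cubes}, with $\phi$ the identity. Let $\rho$ be the least multiple of $\sigma$ exceeding $4\sqrt n\,s$. Inclusions of open sets then induce maps
$$
H(\{U>\rho\})\to H(X\times Y\setminus Q_{4s})\to H(\{U>0\})\to H(X\times Y\setminus Q_0),
$$
and both compositions of two consecutive maps are the natural ones. By \eqref{eq:def},
\begin{equation}\label{eq:compare}
\big|\chi(X\cap gY)-\chi(\psi\cdot g\psi')\big|\le2\beta(Q_{4s}\setminus Q_0)+\beta(\{0<U\le\rho\}).
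\end{equation}
The mean of the first term is estimated by Proposition \ref{prop:cubes}. The second is at most the sum of boundedly many terms $\beta(\{a<U\le a+\sigma\})$. By \eqref{eq:lift}, the set $\{a<U\le a+\sigma\}$ has the same cohomology as
$$
S_a:=\{(x,y,\theta,t):u\le t<u+\sigma,\ \ u'\le a+\sigma-t+\ip z\theta\},
$$
naturally in $a$. It remains to estimate $\int\beta(S_a)\,dg$.

\subsubsection{Intersections of cells}
We first prove \eqref{eq:round1}. Since $2\sigma'\ge\sigma$, the restriction $H(S_{a+2\sigma'})\to H(S_a)$ vanishes. Hence $\beta(S_a)\le\beta(S_{a+2\sigma'}\setminus S_a)$. This difference consists of two sets, on each of which both $u$ and $u'$ are confined to layers. Each of the two is divided into products $D_{v,c}\times D'_{v',c'}\times(c\cap c'_g)$. Here $c'_g$ is defined by inequalities
\begin{equation}\label{eq:cell2}
b'_{w'}\le\ip{gw'}\theta-t<b'_{w'}+\sigma',\qquad w'\sim v',
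\end{equation}
with constants independent of $g$. We claim that
\begin{equation}\label{eq:meet}
\int\beta(c\cap c_g')\,dg\le C\delta^{2(n-1)}s .
\end{equation}

The integrand is at most $C$, since these sets are semialgebraic of bounded complexity. It vanishes unless $|\theta_c+R\theta_{c'}|\le C\delta$, which confines $R$ to a set of measure $C\delta^{n-1}$.

Let $\zeta$ be the component of $gv'-v$ orthogonal to $\theta_c$, and suppose that $|\zeta|$ exceeds a large multiple of $\delta$. Consider the flow that rotates $\theta$ in the plane of $\theta_c$ and $\zeta$, towards $\zeta$, and keeps $t-\ip{\frac12(v+gv')}\theta$ constant. While $|\theta-\theta_c|\le C\delta$, every function in \eqref{eq:cell} and \eqref{eq:cell2} has derivative $\frac12|\zeta|+O(\delta)>0$ along the flow. So each flow line meets $c\cap c'_g$ in a half-open interval or not at all, and $H(c\cap c_g')=0$.

Suppose instead that $|\zeta|\le C\delta$. Then $\ip{gv'-v}\theta=\ip{gv'-v}{\theta_c}+O(s)$ on $c$. Adding the inequalities for $w=v$ and $w'=v'$, we see that $c\cap c_g'$ is empty unless $\ip{gv'-v}{\theta_c}$ lies in a fixed interval of length $Cs$. Thus $z$ is confined to a set of measure $C\delta^{n-1}s$, and \eqref{eq:meet} follows.

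By \eqref{eq:count}, \eqref{eq:meet} and the K\"unneth formula,
$$
\int\beta(S_a)\,dg\le Cs\tau\tau'\le C\int_0^s\nu_t(X)\nu_t(Y)\,dt .
$$
The last step is Chebyshev's inequality for decreasing functions. This proves \eqref{eq:round1}.

For \eqref{eq:round2}, let $h$ be the support function of $gK$. Projecting along the convex fibers in $K$, we find that $S_a$ has the cohomology of a space divided into the products $D_{v,c}\times(c\cap\{F\ge0\})$, where $F:=a+\sigma+h(\theta)-t$. The gradient of $h$ is uniformly Lipschitz on the sphere. So the preceding argument applies with $\nabla h(\theta_c)$ in place of $gv'$. If $|\zeta|$ exceeds a large multiple of $\delta$, the flow shows that the last factor is acyclic. Otherwise $F$ is constant on $c$ up to $O(s)$. Unless the component of $z$ along $\theta_c$ lies in an interval of length $Cs$, the last factor is then either empty or all of $c$. But $H(c)=0$, since the fibers of $c$ over the sphere are half-open intervals. Hence $\int\beta(c\cap\{F\ge0\})\,dg\le C\delta^{n-1}s$, and $\int\beta(S_a)\,dg\le Cs\tau$ by \eqref{eq:count}. \qed

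\section{An application to Weyl's tube theorem}\label{sect:weyl}

Let $(M,g)$ be a closed smooth Riemannian manifold of dimension $d$, and let $\mu_k(M,g)$ be its total Lipschitz--Killing curvatures. Thus $\mu_{d-2j}(M,g)$ is the integral of a polynomial of degree $j$ in the curvature tensor, and the other $\mu_k$ vanish. Weyl's theorem \cite{weyl} states that $\mu_k(u(M))=\mu_k(M,g)$ for every smooth isometric embedding $u:M\to\RR^n$.

\begin{theorem}\label{thm:weyl}
Let $u:M\to\RR^n$ be an embedding of class $C^{1,\alpha}$, where $\frac{d-1}{d+1}<\alpha\le1$. Then $X:=u(M)$ has finite Betti variation. If $u$ is isometric, then $\mu_k(X)=\mu_k(M,g)$ for all $k$. In particular, for all $r>0$ the closed balls $B(z,r)$ satisfy
$$
\int_{\RR^n}\chi(X\cap B(z,r))\,dz=\sum_k\omega_{n-k}\,\mu_k(M,g)\,r^{n-k}.
$$
\end{theorem}

For a smooth embedding and small $r$, the left side is the volume of the tube about $X$.

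\begin{proof}
Mollify $u$ in charts with a symmetric kernel at scale $\epsilon$, and patch the results with a partition of unity. For small $\epsilon$ we obtain smooth embeddings $u_\epsilon$ with
$$
\|u_\epsilon-u\|_{C^0}\le Cs,\qquad\|u_\epsilon-u\|_{C^1}\le C\epsilon^\alpha,\qquad\|u_\epsilon\|_{C^2}\le C\epsilon^{\alpha-1},
$$
where $s:=\epsilon^{1+\alpha}$. Put $X_\epsilon:=u_\epsilon(M)$. The mean number of critical points of linear functions on the flat sections of $X_\epsilon$ is a sum of integrals of absolute values of minors of the second fundamental form (cf.\ \cite{baddeley}). Therefore, for all $t$,
$$
\nu_t(X_\epsilon)\le C\epsilon^{(\alpha-1)d}=Cs^{-p},\qquad p:=d\,\frac{1-\alpha}{1+\alpha}<1 .
$$

Consider the random functions $F=\min_{i\in J}\varsigma_i\ip{e_i}{x-z}$ on $\RR^n$, where $e$ is a random frame and $z$ is uniformly distributed in a large ball. As in the proof of Proposition \ref{prop:cubes}, Lemma \ref{lem:key} applied to $\Delta\times X_\epsilon$ gives $\EE N_t(F\circ u_\epsilon)\le Cs^{-p}$ for all $t$. By Lemma \ref{lem:N} (2), $\EE N_{Cs}(F\circ u)\le Cs^{-p}$. This holds for all small $s$, so Lemma \ref{lem:N} (5) yields
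\begin{equation}\label{eq:holder}
\EE L_{Cs}(F\circ u)+\EE L_{Cs}(F\circ u_\epsilon)\le Cs^{1-p}.
\end{equation}

Let $E$ be the flat through $z$ orthogonal to $e_1,\dots,e_k$. The resolution \eqref{eq:koszul} gives
$$
\beta(X\cap E)\le\beta(M)+\sum_F\beta(\{F\circ u>0\}),\qquad\chi(X\cap E)=\chi(M)+\sum_F(-1)^{|J|}\chi(\{F\circ u>0\}),
$$
where $\emptyset\ne J\subset\{1,\dots,k\}$. The same holds for $X_\epsilon$. Translation of $z$ shifts $F$ by constants, so \eqref{eq:holder} shows that $\BB(X)<\infty$. With \eqref{eq:stab}, it shows also that $|\mu_k(X_\epsilon)-\mu_k(X)|\le Cs^{1-p}$.

Now let $u$ be isometric, and let $g_\epsilon$ be the metric induced by $u_\epsilon$. By Weyl's theorem it remains to show that $\mu_k(M,g_\epsilon)\to\mu_k(M,g)$. We use the commutator estimate of Conti, De Lellis and Sz\'ekelyhidi \cite{cds}. Up to an error $O(\epsilon^{1+\alpha})$, the differential $du_\epsilon$ is an average of linear maps that differ from each other by $O(\epsilon^\alpha)$, and whose induced metrics average to $g+O(\epsilon^2)$. The induced metric is quadratic in the map, so $|g_\epsilon-g|\le C\epsilon^{2\alpha}$.

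By the Gauss equation, the curvature of $g_\epsilon$ is $O(\epsilon^{2\alpha-2})$. In coordinates the curvature tensor is linear in the second derivatives of the metric, up to terms quadratic in the first derivatives, and these are also $O(\epsilon^{2\alpha-2})$. So the same bound holds along the segment from $g$ to $g_\epsilon$. The first variation of $\mu_{d-2j}$ is given by a tensor of degree $j$ in the curvature, which vanishes if $2j=d$ (cf.\ \cite{labbi}). For $2j\le d-1$ we conclude that
$$
|\mu_{d-2j}(M,g_\epsilon)-\mu_{d-2j}(M,g)|\le C\epsilon^{2\alpha+j(2\alpha-2)}\to0,
$$
since $\alpha>\frac{d-1}{d+1}\ge\frac j{j+1}$. The last assertion of the theorem is \eqref{eq:pkf} with $Y$ a ball.
\end{proof}

The exponent in the first assertion cannot be lowered. Suppose that $0<\alpha<\frac{d-1}{d+1}$, and choose $\ell_i>0$ with $\sum\ell_i^d<\infty$ and $\sum\ell_i^{\alpha d+1+\alpha}=\infty$. On a flat piece of a closed hypersurface in $\RR^{d+1}$, raise disjoint bumps of widths $\ell_i$ and heights $\ell_i^{1+\alpha}$. The result is of class $C^{1,\alpha}$. The hyperplanes that cut a separate component from the $i$th bump have measure at least a constant times $\ell_i^{\alpha d+1+\alpha}$, so the Betti variation is infinite.

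\end{document}
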